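\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbf D}
\newcommand{\En}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Hol}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\dg}{^\dagger}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\wind}{wind}

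\title[Singularity of Dual Harmonic Measures]{Stationary Planar Random Graphs and Their Duals:\\ Singularity of Harmonic Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Random walks on a hyperbolic stationary plane graph and on its dual converge to a common circle at infinity. We prove that their harmonic measures are either mutually singular or equivalent. In the second case the graph has a distinguished boundary point, the only one from which the two measures look proportional. It follows that the measures are singular for every hyperbolic unimodular plane graph of finite expected degree. Each such graph, marked with a boundary point, also gives a stationary graph with no stationary dual. Lyons and White discovered both phenomena on dyadic lattice graphs. Our main step is deterministic: a plane network and its dual never induce proportional Dirichlet energies on the circle.
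\end{abstract}

\maketitle

\section{Introduction}

For unimodular random plane graphs, passing to the dual changes very little. The dual can be rooted so as to be unimodular \cite[Example 9.6]{AL}, and it falls on the same side of the hyperbolic--parabolic dichotomy of Angel, Hutchcroft, Nachmias and Ray \cite{AHNR2}. On the hyperbolic side, one describes a random walk by its limit on a circle at infinity, usually obtained from a circle packing or a square tiling \cite{BS,AHNR1,HP}. The law of that limit is the harmonic measure.

Lyons and White \cite{LW} studied duality in the larger class of stationary random graphs of Benjamini and Curien \cite{BC}. Curien had asked whether these have stationary duals. Lyons and White showed that dyadic lattice graphs do not, and traced the failure to harmonic measure: the primal and dual walks have mutually singular limits. Their proof uses reflections special to those graphs, together with an exact computation of the dual harmonic measure. This leaves open how widespread the phenomenon is.

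\begin{Question}\label{q.main}
For which stationary random plane graphs are the harmonic measures of the graph and of its dual mutually singular?
\end{Question}

Call a plane graph \defn{hyperbolic} if it has a nonconstant harmonic function of finite energy. For bounded degrees this is the same as transience \cite{BS}, and for unimodular graphs of finite expected degree it is the notion of \cite[Theorem 1]{AHNR2}. We show that a hyperbolic stationary plane graph has a canonical boundary circle, to which both walks converge. Our main theorem (Theorem~\ref{t.dichotomy}) answers Question~\ref{q.main} for these graphs. Almost surely, either
\begin{itemize}
\item the two harmonic measures are mutually singular, or
\item they are equivalent, and there is exactly one boundary point from which they are proportional.
\end{itemize}
The edges may carry arbitrary positive conductances, and no moment condition is imposed on these or on the degrees.

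A hyperbolic unimodular graph cannot distinguish a boundary point. Therefore \emph{the primal and dual harmonic measures are mutually singular for every hyperbolic unimodular plane graph of finite expected degree} (Theorem~\ref{t.unimodular}). This applies to the hyperbolic Poisson--Delaunay graph and its Voronoi dual, and to Curien's stochastic hyperbolic triangulations; see \cite[Section 2]{AHNR1} for these models. It also applies to every regular tessellation of the hyperbolic plane, even one that is isomorphic to its dual. As far as we know, the result is new in all these cases. Moreover, marking any of these graphs with a random boundary point gives a negative answer to Curien's question for marked graphs (Corollary~\ref{c.curien}). Dyadic lattice graphs do have a distinguished boundary point, and we show that doubling some of their edges moves them from the first case to the second.

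The closest other results compare harmonic measure with Lebesgue measure. B\'enard \cite{Benard} and Kosenko and Tiozzo \cite{KT} recently proved singularity for finitely supported walks on cocompact Fuchsian groups. Bogachev \cite{Bogachev} treated many lattices in higher dimensions, and Sakamoto \cite{Sakamoto} treated Poisson--Delaunay graphs. We share with \cite{KT,Sakamoto} the plan of showing that nonsingularity would make two measures on pairs of boundary points proportional. There are two new difficulties. First, that reduction normally rests on ergodicity for pairs of boundary points, which is not available without unimodularity. We use a planar monotonicity instead. Second, neither of our two measures is explicit. We prove that they are never proportional, whether or not the graph is stationary (Theorem~\ref{t.selfdual}).

In Section~\ref{s.circle} we fix notation and construct the boundary circle. Section~\ref{s.naim} describes the energy of a boundary function and defines harmonic measure from a boundary point. Section~\ref{s.selfdual} proves the deterministic theorem, and Section~\ref{s.stationary} applies it to stationary graphs. Section~\ref{s.optimal} shows that the second case of the dichotomy occurs.

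\section{Notation and the Boundary Circle}\label{s.circle}

A \defn{plane network} $G$ is an infinite connected graph with conductances $c(e)>0$, embedded in the oriented plane so that every compact set meets finitely many edges and every face is bounded. Loops and multiple edges are allowed. Write $V$ for its vertices and $V\dg$ for its faces. The dual network $G\dg$ has vertex set $V\dg$ and conductances $1/c(e)$. A \defn{corner} is an incident pair $(x,f)\in V\times V\dg$. The random walks on $G$ and $G\dg$ are $(X_n)$ and $(Y_n)$, and $o\in V$ is a root.

An oriented edge $e$ has tail $e^-$, head $e^+$, right face $e^R$ and left face $e^L$. For $p\colon V\to\R$ and $q\colon V\dg\to\R$, put $dp(e):=p(e^+)-p(e^-)$ and $dq(e):=q(e^L)-q(e^R)$. Counting each edge once, define
\[
\En(p):=\sum_e c\,(dp)^2,\qquad \En\dg(q):=\sum_e (dq)^2/c,\qquad \langle p,q\rangle:=\sum_e dp\,dq .
\]
We use $\En(\cdot,\cdot)$ and $\En\dg(\cdot,\cdot)$ for the associated bilinear forms. Let $\D$ be the space of functions on $V$ with $\|p\|^2:=\En(p)+p(o)^2<\infty$, and let $\D_0$ be the closure of the finitely supported ones. Define $\D\dg$ and $\D_0\dg$ likewise. The pairing $\langle p,q\rangle$ is bounded on $\D\times\D\dg$, and it vanishes if $p\in\D_0$ or $q\in\D_0\dg$.

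A function $p$ is harmonic iff it has a \defn{conjugate}, that is, a function $q$ with $dq=c\,dp$. The conjugate is harmonic on $G\dg$ and has the same energy. Thus, if $G$ is hyperbolic, then so is $G\dg$, and both are transient.

We recall some facts about transient networks from \cite[Chapters 2 and 9]{LP}. For $p\in\D$, the limit $p_\infty:=\lim p(X_n)$ exists a.s.\ \cite{ALP}. The function $x\mapsto\E_x[p_\infty]$ is harmonic, differs from $p$ by an element of $\D_0$, and has energy at most $\En(p)$. Let $c(y)$ be the total conductance at $y$, and let $g(x,y)$ be the expected number of visits to $y$ from $x$, divided by $c(y)$. Then $g(\cdot,x)\in\D_0$, and the unit current $i_x:=-c\,dg(\cdot,x)$ satisfies
\begin{equation}\label{e.current}
\sum_e i_x\,dp=\E_x[p_\infty]-p(x)\qquad(p\in\D).
\end{equation}
If $\Phi$ is a square-integrable shift-invariant function of the walk and $h(x):=\E_x[\Phi]$, then summing martingale increments gives
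\begin{equation}\label{e.var}
\Var_x(\Phi)=\sum_y g(x,y)\sum_{e^-=y}c(e)\,dh(e)^2 .
\end{equation}
As $g(o,y)\le g(o,o)$, the map $p\mapsto p_\infty$ is bounded from $\D$ to $L^2(\P_o)$. Finally,
\begin{equation}\label{e.max}
\P_o\bigl[\sup\nolimits_n|p(X_n)|>M\bigr]\le C\|p\|^2/M^2 .
\end{equation}
For the harmonic part of $p$, this is Doob's inequality. For the part in $\D_0$, it holds because the probability of hitting a set is at most $g(o,o)$ times its capacity.

\begin{Definition}
A \defn{drawing} of $G$ is an orientation-preserving homeomorphism of the plane onto the open unit disc under which, for each $\epsilon>0$, only finitely many faces have diameter above $\epsilon$. If $X_n$ converges a.s.\ to a point $X_\infty$ of the unit circle, then the law $\nu_x$ of $X_\infty$ under $\P_x$ is the \defn{harmonic measure}. A drawing is \defn{admissible} if this convergence holds and $\nu:=\nu_o$ has full support and no atoms. A plane network is \defn{admissible} if it is hyperbolic and has an admissible drawing.
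\end{Definition}

The measures $\nu_x$ have bounded densities with respect to one another. We write $(\xi,\xi')$ for the open anticlockwise arc from $\xi$ to $\xi'$. The following \defn{dipoles} will serve as coordinates on the circle.

\begin{Lemma}\label{l.dipole}
Let $G$ be transient. For each oriented edge $e$, there is a function $q_e\in\D\dg$ with $|q_e|\le1$ such that
\begin{enumerate}
\item[(a)] $\langle p,q_e\rangle=\E_{e^+}[p_\infty]-\E_{e^-}[p_\infty]$ for all $p\in\D$;
\item[(b)] $\En\dg(q,q_e)=dq(e)/c(e)$ for all $q\in\D\dg$;
\item[(c)] in every drawing in which $X_n$ converges a.s., $q_e$ has a limit at each point of the circle that is not an atom of $\nu$, and these limits satisfy
\[
q_e(\xi')-q_e(\xi)=\nu_{e^+}(\xi,\xi')-\nu_{e^-}(\xi,\xi').
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi_e$ be the unit flow along $e$. The flow $\chi_e+i_{e^+}-i_{e^-}$ has no sources, so it equals $dq_e$ for a unique $q_e$ with $q_e(e^R)=0$. Part (a) follows from \eqref{e.current}, and (b) from $\langle g(\cdot,x),q\rangle=0$.

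Generate the wired spanning forest by Wilson's method rooted at infinity \cite[Section 5]{BLPS}. Each vertex $x$ then has a ray $L_x$, distributed as the loop-erased walk from $x$, and two rays that meet coincide from there on. Regarded as a flow, $L_x$ has expectation $i_x$ by Kirchhoff's theorem. The flow $\chi_e+L_{e^+}-L_{e^-}$ is zero, a simple cycle, or a bi-infinite simple path. Hence it equals $d\mathbf q$ for a random function $\mathbf q$ with $\mathbf q(e^R)=0$ and $|\mathbf q|\le1$, and $q_e=\E[\mathbf q]$.

In a drawing as in (c), the ray $L_{e^\pm}$ converges to a point $\eta^\pm$ of law $\nu_{e^\pm}$. The function $\mathbf q$ is constant near every other point of the circle, and its increment from $\xi$ to $\xi'$ is $\one[\eta^+\in(\xi,\xi')]-\one[\eta^-\in(\xi,\xi')]$. Bounded convergence gives (c).
\end{proof}

\begin{Proposition}\label{p.canonical}
All admissible drawings of an admissible network give the same compactification of $V\cup V\dg$, and the dual walk converges a.s.\ to its boundary.
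\end{Proposition}

\begin{proof}
In an admissible drawing, each $q_e$ extends continuously to the circle. If $\xi\ne\xi'$, then $x\mapsto\nu_x(\xi,\xi')$ is nonconstant by L\'evy's zero-one law, so some $q_e$ separates $\xi$ from $\xi'$. Therefore a sequence of faces tending to infinity converges iff every $q_e$ converges along it. This criterion does not involve the drawing, and the dual walk satisfies it because $q_e\in\D\dg$.
\end{proof}

We denote this boundary circle by $\partial G$. Let $\nu_f\dg$ be the law of $Y_\infty$ when $Y_0=f$, and write $\nu\dg$ for any one of these measures. For a regular hyperbolic tessellation, $\partial G$ is the usual circle at infinity. For the unimodular triangulations of \cite[Theorem 1.3]{AHNR1}, it is the boundary of the circle packing.

Lemma~\ref{l.dipole} applied to $G\dg$ gives dipoles $p_e\in\D$. By (b), the dipoles and the constants span dense subspaces of $\D$ and of $\D\dg$.

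\begin{Proposition}\label{p.drawing}
If two independent walks from $o$ a.s.\ share only finitely many vertices, then $G$ has an admissible drawing.
\end{Proposition}

\begin{proof}
Let $L_1,L_2,\ldots$ be independent loop-erased walks from $o$. They have pairwise disjoint tails $R_1,R_2,\ldots$, which are cyclically ordered at infinity. Put $U_1:=0$, and for $j\ge2$ let $U_j$ be the limiting frequency of the rays lying anticlockwise between $R_1$ and $R_j$. The order is exchangeable, so $U_2,U_3,\ldots$ are IID uniform on $[0,1]$ and induce it. By the law of large numbers, $U_j$ is also the conditional probability that one further loop-erased walk lies between $R_1$ and $R_j$. Fix a typical realisation.

By the Schoenflies theorem, finitely many disjoint proper rays can be straightened simultaneously. Thus there are nested Jordan curves $C_2,C_3,\ldots$ exhausting the plane such that $C_n$ surrounds the initial points of $R_1,\ldots,R_n$ and meets each of these rays once. Map $C_n$ to the circle of radius $1-1/n$, sending its point on $R_j$ to angle $2\pi U_j$ for $j\le n$. Map the pieces of these rays between $C_n$ and $C_{n+1}$ to radial segments. Extend to the remaining cells by the Schoenflies theorem.

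The rays $R_1,\ldots,R_n$ cut the outside of $C_n$ into sectors, whose maximal diameter tends to $0$ as $n\to\infty$. All but finitely many faces lie within a sector, so we have a drawing. A new walk meets each $R_j$ finitely often, so it eventually stays in the sector that contains the tail of its loop-erasure. Hence it converges, and its limit is uniformly distributed.
\end{proof}

\section{Harmonic and Na\"im Measures: Basic Properties}\label{s.naim}

Throughout this section, $G$ is admissible. Each $q_e$ is continuous on $\partial G$, and each $p_e$ has a limit at $\nu$-a.e.\ point. By density of the dipoles, every $p\in\D$ therefore satisfies $p_\infty=u(X_\infty)$ for some $u\in L^2(\nu)$, its \defn{boundary value}, and the same holds for $\D\dg$. Let $\B$ and $\B\dg$ be the spaces of boundary values. We extend $u\in\B$ to $V$ by $u(x):=\int u\,d\nu_x$, and $\En(u)$ denotes the energy of this harmonic extension. We treat $\B\dg$ in the same way. The rest of this section is stated for $G$, and holds with the same proofs for $G\dg$.

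Let $Q$ be the interlacement measure on bi-infinite paths modulo time shift \cite{Teixeira}. It is invariant under time reversal and is characterised as follows. For finite $K\subset V$, parametrise the paths that visit $K$ so that they first do so at time $0$. On the paths with $X_0=x$, the joint measure of past and future is $c(x)\,\P_x[\,\cdot\,,\text{ no return to }K]\otimes\P_x$.

\begin{Definition}
The \defn{Na\"im measure} $N$ is the image of $Q$ under $(X_{-\infty},X_\infty)$. That of $G\dg$ is $N\dg$.
\end{Definition}

The measure $N$ is symmetric and does not depend on the root. It has a density $\Theta$ with respect to $\nu\times\nu$, and taking $K=\{o\}$ shows that $\Theta\ge1/g(o,o)$. The next formula is classical \cite{Silverstein}; we include a short proof.

\begin{Proposition}\label{p.douglas}
A measurable function $u$ on $\partial G$ belongs to $\B$ iff
\[
\tfrac12\iint\bigl(u(\xi)-u(\eta)\bigr)^2\,dN(\xi,\eta)<\infty ,
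\]
and then this quantity equals $\En(u)$.
\end{Proposition}

\begin{proof}
Either condition implies $u\in L^2(\nu)$, so $u$ has a harmonic extension. Let $M_K:=u(X_\infty)-u(x)$ on the paths that enter $K$ at $x$, and $M_K:=0$ on those that miss $K$. By \eqref{e.var} and the last-exit decomposition,
\[
\int M_K^2\,dQ=\sum_y\P_y[\text{hit }K]\sum_{e^-=y}c(e)\,du(e)^2 ,
\]
which increases to $2\En(u)$ as $K\uparrow V$. Given the past and the entry point, the mean of $u(X_\infty)$ is $u(x)$. Hence the left side is at most $\int\bigl(u(X_\infty)-u(X_{-\infty})\bigr)^2\,dQ$. Since $M_K\to u(X_\infty)-u(X_{-\infty})$ a.e., Fatou's lemma gives the opposite inequality in the limit.
\end{proof}

For the remainder of this section, assume that $\nu\dg$ also has full support. The following inequality is a boundary version of the positivity of circular minors \cite{CIM}.

\begin{Lemma}\label{l.crossing}
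The measure $N$ is finite on products of disjoint closed arcs. If Borel sets $A,B,I,I'$ lie in four disjoint arcs in this cyclic order, and $A\cup B$ is at positive distance from $I\cup I'$, then
\[
N(I\times A)\,N(I'\times B)\le N(I\times B)\,N(I'\times A).
\]
\end{Lemma}

\begin{proof}
Two disjoint closed arcs leave two gaps. By L\'evy's law, there are faces $f,f'$ such that $\nu\dg_f$ gives mass above $3/4$ to one gap and $\nu\dg_{f'}$ does so to the other. Sum the dipoles $p_e$ along a dual path from $f$ to $f'$. The boundary values of this sum on one arc differ by at least $1/2$ from those on the other, so Proposition~\ref{p.douglas} gives finiteness.

If the inequality fails, then for some $\lambda>0$ we have $N(I\times A)>\lambda N(I\times B)$ and $N(I'\times A)<\lambda N(I'\times B)$. Put $h(x):=\nu_x(A)-\lambda\nu_x(B)$. Stopping the walk when $h\le0$ shows that
\[
h(x)\le\P_x\bigl[X_\infty\in A\text{ and }h(X_n)>0\text{ for all }n\ge0\bigr].
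\]
Apply this at the entry point to $K$, integrate over the paths that come from $I$, and let $K\uparrow V$. Dominated convergence yields
\[
0<N(I\times A)-\lambda N(I\times B)\le Q\bigl[X_{-\infty}\in I,\ X_\infty\in A,\ h(X_n)>0\text{ for all }n\bigr].
\]
Thus some path in $\{h>0\}$ joins $I$ to $A$. Likewise, some path in $\{h<0\}$ joins $I'$ to $B$. These paths are disjoint although their endpoints interlace, which contradicts planarity.
\end{proof}

This allows us to start the walk at a boundary point, approached from either side.

\begin{Proposition}\label{p.fromboundary}
For each $\zeta\in\partial G$, there is a Radon measure $m_{\zeta+}$ on $\partial G\setminus\{\zeta\}$, equivalent there to $\nu$ and unique up to a constant factor, such that
\begin{equation}\label{e.ratio}
\frac{N(I\times A)}{N(I\times B)}\longrightarrow\frac{m_{\zeta+}(A)}{m_{\zeta+}(B)}\qquad\text{as the arc $I=(\zeta,\zeta')$ shrinks},
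\end{equation}
whenever $A,B$ are at positive distance from $\zeta$ and $\nu(B)>0$. The arcs $(\zeta',\zeta)$ define $m_{\zeta-}$ in the same way. Moreover:
\begin{enumerate}
\item[(a)] as $\xi\ne\zeta$ tends to $\zeta$ from the side $\pm$, these ratios for both $m_{\xi+}$ and $m_{\xi-}$ tend to those for $m_{\zeta\pm}$;
\item[(b)] for $\nu$-a.e.\ $\xi$ that is not an atom, $m_{\xi+}$ and $m_{\xi-}$ are multiples of $\Theta(\xi,\cdot)\,\nu$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By comparing $A$ and $B$ separately with a small arc near $\zeta$, we may assume that they lie in disjoint closed arcs avoiding $\zeta$. Let $r(I)$ be the left side of \eqref{e.ratio}. By Lemma~\ref{l.crossing}, $r(I)$ is monotone as $I$ runs through successive disjoint arcs of the gap containing $\zeta$. Also, $r(I\cup I')$ lies between $r(I)$ and $r(I')$ for disjoint $I,I'$. Hence the limit exists. It lies between $r(I_1)$ and $r(I_2)$, where $I_1,I_2$ are fixed arcs on the two sides of $\zeta$. As a function of $A$, it is therefore a measure equivalent to $\nu$. The limits at $\zeta+$ and $\zeta-$ are the one-sided limits of a single monotone function of $\zeta$, which gives (a). Part (b) is Lebesgue's differentiation theorem, applied to countably many arcs $A,B$.
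\end{proof}

\begin{Definition}
The harmonic measures are \defn{proportional from $\zeta$} if $m\dg_{\zeta+}$ is a multiple of $m_{\zeta+}$ or $m\dg_{\zeta-}$ is a multiple of $m_{\zeta-}$.
\end{Definition}

\section{Self-Duality at Infinity}\label{s.selfdual}

\begin{Theorem}\label{t.selfdual}
For no admissible plane network is $N\dg$ a constant multiple of $N$.
\end{Theorem}

Here is the idea. If the two measures agreed, then the boundary values of discrete holomorphic functions would form a \emph{complex} vector space. We could then factor $e^{z\psi}$, for a suitable real function $\psi$ and every $z\in\C$, into a holomorphic and an antiholomorphic part. An area estimate shows that the factors do not vanish inside the disc. Liouville's theorem in the variable $z$ then forces each factor to take the same value at a vertex as at a neighbouring face. Such a function is constant.

The nonvanishing is an analogue of Coburn's lemma on Toeplitz operators \cite{Coburn}, and the areas are those of the rectangles in \cite{BSST}. Astala and P\"aiv\"arinta \cite{AP}, in their solution of Calder\'on's problem, also use the fact that a quotient of solutions for reciprocal conductivities has positive real part.

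Until the end of this section, suppose that $N\dg$ is a multiple of $N$. Multiplying all conductances by $a$ multiplies $N$ by $a$ and $N\dg$ by $1/a$, so we may assume $N\dg=N$. Then $\nu\dg$ is equivalent to $\nu$, and all dipoles extend continuously to $\partial G$. By Proposition~\ref{p.douglas}, $\B=\B\dg$ and $\En=\En\dg$ on this space. The two Hilbert norms on it are equivalent by the closed graph theorem. Write $\B_\C$ for its complexification.

For $u,v\in\B$, put $\omega(u,v):=\langle p,q\rangle$, where $p\in\D$ and $q\in\D\dg$ are any functions with boundary values $u$ and $v$. Call a function on $\partial G$ \defn{Lipschitz} if its increment over every arc is bounded in modulus by a constant times the $(\nu+\nu\dg)$-measure of the arc. The boundary values of dipoles are Lipschitz.

\begin{Lemma}\label{l.stokes}
The form $\omega$ is antisymmetric, and $\omega(u,v)=\oint u\,dv$ whenever $v$ is Lipschitz.
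\end{Lemma}

\begin{proof}
By Lemma~\ref{l.dipole}, the formula holds for all $u$ if $v$ is in the span of the constants and the $q_e$. Integration by parts gives antisymmetry on this dense subspace, and hence on $\B$. Given $u$ and a Lipschitz $v$, take $u_n\to u$ from that subspace. Then $\omega(u_n,v)=-\oint v\,du_n=\oint u_n\,dv$. Now use that $u_n\to u$ in $L^2(\nu+\nu\dg)$.
\end{proof}

Let $\Hol$ be the set of $u+iv\in\B_\C$ such that the harmonic extensions of $u$ to $V$ and of $v$ to $V\dg$ satisfy $dv=c\,du$. Write $\overline\Hol$ for the set of their complex conjugates.

\begin{Lemma}\label{l.complex}
The set $\Hol$ is a closed complex subspace, $\Hol+\overline\Hol=\B_\C$, and $\Hol\cap\overline\Hol=\C$.
\end{Lemma}

\begin{proof}
Harmonic conjugation defines an isometry $J$ of $(\B/\R,\En)$ onto itself, with $\omega(u,Jv)=\En(u,v)$. Antisymmetry gives
\[
\En(Ju,v)=\omega(Ju,Jv)=-\omega(Jv,Ju)=-\En(u,Jv),
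\]
so $J^2=-1$. All the claims follow, since $u+iv\in\Hol$ iff $v=Ju$ modulo constants.
\end{proof}

We next find a function $\psi$ whose multiplication operator nearly preserves $\Hol$. For a function $\varphi$ on $V$ or $V\dg$, let $\widehat\varphi(e)$ be the average of its values at the two ends of $e$ or of the dual edge. Call $\Psi\colon V\to\R$ \defn{tame} if it extends continuously to $\partial G$ and $\varphi\mapsto\widehat\varphi\,d\Psi$ is a compact operator from $\D$ to $\ell^2(c)$. Define tameness on $V\dg$ similarly. Composing finitely many tame functions with a Lipschitz map $\R^n\to\R$ gives a tame function.

\begin{Lemma}\label{l.tame}
All dipoles are tame.
\end{Lemma}

\begin{proof}
By symmetry, it suffices to treat $p=p_{e_0}$. We first claim that connected sets of vertices whose diameter is bounded below are hit from $o$ with probability bounded below. Otherwise there are finite paths with diameters bounded below and hitting probabilities tending to $0$. They eventually avoid each finite set, so a subsequence of them crosses the sector over a fixed open arc $I$, ever closer to the circle. A walk with $X_\infty\in I$ meets all but finitely many paths of this subsequence. This contradicts $\nu(I)>0$.

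Fix $\epsilon>0$. By this claim, \eqref{e.max} and uniform continuity of $p$, there is an $M$ with the following property. If $\|\varphi\|\le1$, then every component $S$ of $\{|\varphi|>M\}$ avoids the ends of $e_0$, and $p$ stays within $\epsilon$ of a constant $a_S$ on $S$ and its neighbours. Suppose first that $\varphi$ is bounded, and put $\varphi_S:=(|\varphi|-M)\one_S$. Lemma~\ref{l.dipole}(b) gives $\En\bigl(\varphi_S^2\,(p-a_S),p\bigr)=0$, that is,
\[
\sum_e c\,\widehat{\varphi_S^2}\,(dp)^2=-2\sum_e c\,(\widehat p-a_S)\,\widehat{\varphi_S}\,d\varphi_S\,dp .
\]
By the Cauchy--Schwarz inequality, the left side is at most $4\epsilon^2\En(\varphi_S)$. Since $\sum_S\En(\varphi_S)\le1$, every set $E'$ of edges satisfies
\[
\sum_{e\in E'}c\,\widehat\varphi^{\,2}(dp)^2\le2M^2\sum_{e\in E'}c\,(dp)^2+8\epsilon^2 .
\]
This extends to unbounded $\varphi$ by truncation. Taking $E'$ to be the complement of a large finite set shows that the operator is a norm limit of operators of finite rank.
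\end{proof}

\begin{Lemma}\label{l.psi}
Some nonconstant real Lipschitz function $\psi$ on $\partial G$ has a tame extension $\Psi$ to $V$ and a tame extension $\Psi\dg$ to $V\dg$.
\end{Lemma}

\begin{proof}
For real $a$, the set $\{q_e>a\}$ is connected in $G\dg$. Indeed, if a component $S$ missed $e^L$, then $q:=(q_e-a)\one_S$ would have $\En\dg(q,q_e)>0\ge dq(e)$, contrary to Lemma~\ref{l.dipole}(b). Similarly, $\{q_e<a\}$ is connected. By planarity, $q_e-a$ cannot alternate in sign at four points of $\partial G$. Thus $q_e$ is monotone on each of two complementary arcs. The same holds for $p_e$.

At $\nu$-a.e.\ point, one of the measures $\nu_{e^+}-\nu_{e^-}$ has nonzero density. Otherwise $\nu_x(A)$ would be constant in $x$ for some $A$ with $0<\nu(A)<1$, contrary to L\'evy's law. The same is true for the dual. Hence there are dipoles $p\in\D$ and $q\in\D\dg$, and a closed arc $I$ on which both are monotone and the minimum $|dp|\wedge|dq|$ of their variation measures is nonzero.

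Choose a nonzero signed measure $\sigma$ of total mass $0$, with compact support in the interior of $I$, such that $|\sigma|\le|dp|\wedge|dq|$. Let $\psi$ be its primitive vanishing outside $I$. On $I$, we have $\psi=\alpha(p)$ for a bounded Lipschitz map $\alpha\colon\R\to\R$. The $p_e$ separate points of $\partial G$. By compactness, some bounded Lipschitz function $\chi$ of finitely many of them equals $1$ on the support of $\psi$ and $0$ on $\partial G\setminus I$. Take $\Psi:=\chi\,\alpha(p)$, and construct $\Psi\dg$ from $q$ in the same way.
\end{proof}

Since $d(\Psi u)=\widehat\Psi\,du+\widehat u\,d\Psi$, multiplication by $\psi$ is bounded on $\B_\C$. We therefore have an entire family of bounded complex-linear operators
\[
T_z\colon\Hol\oplus\overline\Hol\to\B_\C,\qquad T_z(F,H):=F-e^{z\psi}H\qquad(z\in\C).
\]

\begin{Lemma}\label{l.fredholm}
Each $T_z$ is Fredholm of index $1$.
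\end{Lemma}

\begin{proof}
Let $p\in\D$ and $q\in\D\dg$ have boundary values $u'$ and $v'$. For $\varphi\in\B$, extended harmonically to $V$, we have $\omega(\varphi,v'-Ju')=\sum_e d\varphi\,(dq-c\,dp)$. Thus $\En(v'-Ju')\le\sum_e(dq-c\,dp)^2/c$. Given $F=u+iv\in\Hol$, apply this to $p=\Psi u$ and $q=\Psi\dg v$, for which
\[
dq-c\,dp=\bigl(\widehat{\Psi\dg}-\widehat\Psi\bigr)\,c\,du+\widehat v\,d\Psi\dg-c\,\widehat u\,d\Psi .
\]
Each term is a compact function of $F$ with values in $\ell^2(1/c)$: the first because $\widehat{\Psi\dg}-\widehat\Psi$ tends to $0$ at infinity, and the others by tameness. So multiplication by $\psi$ is compact as a map $\Hol\to\B_\C/\Hol$. Since $\psi$ is real, the same holds for $\overline\Hol$.

Let $\Pi$ be a bounded projection onto $\Hol$ whose kernel is a hyperplane in $\overline\Hol$. Then $\Pi$ commutes modulo compact operators with $\psi$, and hence with $e^{z\psi}$. The restriction of $T_z$ to the hyperplane $\Hol\oplus\ker\Pi\cong\B_\C$ is $\Pi-e^{z\psi}(1-\Pi)$. Modulo compact operators, this has the inverse $\Pi-e^{-z\psi}(1-\Pi)$. Thus $T_z$ is Fredholm. Its index is that of $T_0$, which is $1$ by Lemma~\ref{l.complex}.
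\end{proof}

To study the kernel of $T_z$, we need to divide by an exponential inside the disc. Fix $\tau\in\C$. Choose $k\colon V\to\C$ and $k\dg\colon V\dg\to\C$, equal to $e^{\tau\Psi}$ and $e^{\tau\Psi\dg}$ outside a finite set, such that for some $\delta>0$,
\begin{equation}\label{e.delta}
\Re\bigl(k(x)\overline{k\dg(f)}\bigr)\ge\delta\qquad\text{at every corner }(x,f).
\end{equation}
This is possible because $\Psi(x)-\Psi\dg(f)$ tends to $0$ along corners. Indeed, multiply $\Psi$ and $\Psi\dg$ by a cutoff that vanishes on a large finite set and increases slowly to $1$ with distance in the vertex--face incidence graph, and then exponentiate.

Let $p\in\D$ and $q\in\D\dg$. For an edge $e$ and $s,t\in[0,1]$, let $p_s,k_s$ be the linear interpolations from $e^-$ to $e^+$, and $q_t,k\dg_t$ those from $e^R$ to $e^L$. Define $W=W_e(s,t)\in\C$ by the real-linear system
\[
\Re(Wk_s)=p_s,\qquad\Im(Wk\dg_t)=q_t .
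\]
Its determinant is $\Re\bigl(k_s\overline{k\dg_t}\bigr)$, which is at least $\delta$ by \eqref{e.delta}. Differentiating the system gives
\begin{equation}\label{e.jac}
\Jac W=\frac{\bigl(dp-\Re(W\,dk)\bigr)\bigl(dq-\Im(W\,dk\dg)\bigr)}{\Re\bigl(k_s\overline{k\dg_t}\bigr)} .
\end{equation}
For a continuous, compactly supported $\rho\colon\C\to\R$, put
\[
A_k(p,q):=\sum_e\int_0^1\!\!\int_0^1\rho(W_e)\,\Jac W_e\,ds\,dt .
\]
The integrand is bounded by $C(|dp|+|dk|)(|dq|+|dk\dg|)$. This bound depends continuously on $(p,q)$ as an element of $\ell^1$, so $A_k$ is continuous on $\D\times\D\dg$. Write $A_1$ for the same functional with $k\equiv k\dg\equiv1$.

\begin{Lemma}\label{l.area}
Let $Z\in\B_\C$. If $p+iq$ has boundary value $e^{\tau\psi}Z$ and $p'+iq'$ has boundary value $Z$, then $A_k(p,q)=A_1(p',q')$.
\end{Lemma}

\begin{proof}
If $\rho(w)=\alpha'(\Re w)\beta'(\Im w)$, then $A_1(p',q')=\omega\bigl(\alpha(\Re Z),\beta(\Im Z)\bigr)$. Sums of such products approximate every $\rho$ uniformly. Hence $A_1(p',q')$ depends only on $Z$, and does so continuously. When $Z$ is Lipschitz, Lemma~\ref{l.stokes} and Green's formula show that it equals
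\begin{equation}\label{e.wind}
\int_\C\rho(w)\,\wind(Z-w)\,d^2w ,
\end{equation}
where $\wind$ is the winding number about $0$. By continuity and density, it remains to show that $A_k(p,q)$ equals \eqref{e.wind} when $p$ and $q$ are finite combinations of dipoles and constants. In that case $Z$ is Lipschitz, so its range has area $0$.

For a.e.\ $w$, the functions $p^w:=p-\Re(wk)$ and $q^w:=q-\Im(wk\dg)$ have no zeros on $V$ and $V\dg$. They extend continuously to $\partial G$, where $p^w+iq^w=e^{\tau\psi}(Z-w)$ does not vanish and has winding number $\wind(Z-w)$.

Mark a point in each angle between consecutive edges at a vertex, and join the four marked points around each edge to form a quadrilateral. The rest of the disc consists of one cell for each vertex and one for each face. Map the quadrilateral of $e$ to $\C$ by $(s,t)\mapsto p^w_s+iq^w_t$. The boundary of a vertex cell goes into a vertical segment, and that of a face cell into a horizontal segment. These segments avoid $0$. Extend the map to each cell with values in its segment. The result is continuous on the closed disc, so $\wind(Z-w)$ is its number of zeros, counted with orientation.

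There is one zero for each edge across which both $p^w$ and $q^w$ change sign, and its orientation is the sign of $dp^w\,dq^w$. These zeros are exactly the solutions of $W_e(s,t)=w$, and by \eqref{e.jac} the sign is that of $\Jac W_e$. The change-of-variables formula completes the proof.
\end{proof}

For $F\in\B_\C$, write $F(x):=\int F\,d\nu_x$ and $F(f):=\int F\,d\nu\dg_f$.

\begin{Lemma}\label{l.nozero}
If $(F,H)\ne0$ lies in the kernel of $T_z$, then $\Re F(x)+i\Im F(f)\ne0$ at every corner $(x,f)$.
\end{Lemma}

\begin{proof}
Since $F=e^{z\psi}H$, we have $F\ne0$, and we may assume that $F$ is not constant. Let $u(x):=\Re F(x)$ and $v(f):=\Im F(f)$. Let $R_e$ be the rectangle whose vertices are the values $u(x)+iv(f)$ at the four corners of $e$. As $dv=c\,du$, each $R_e$ either is a point or has positive area.

Take $\tau:=-\bar z$, so that $\overline H=e^{\tau\psi}\overline F$. Since $\overline H\in\Hol$, it is the boundary value of some $p+iq$ with $dq=c\,dp$. For real $y,a,b$, we have $(y-a)(cy-b)\ge-(ca^2+b^2/c)/2$. Thus \eqref{e.jac} gives
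\[
\Jac W_e\ge-\frac{|W_e|^2}{2\delta}\Bigl(c\,|dk|^2+|dk\dg|^2/c\Bigr).
\]
Let $\rho$ be radial with $0\le\rho(w)\le|w|^{-2}$. By Lemma~\ref{l.area},
\[
\sum_e\int_{R_e}\rho(w)\,d^2w=-A_1(u,-v)=-A_k(p,q)\le\frac{\En(k)+\En\dg(k\dg)}{2\delta}.
\]
The bound is finite and does not depend on $\rho$, so $|w|^{-2}$ is integrable over every $R_e$. Hence no rectangle of positive area has $0$ as a vertex. If $u+iv$ vanished at one corner, then the rectangles of the edges at that corner would equal $\{0\}$. By connectedness, so would all the others, and $F$ would be $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.selfdual}]
Fix a corner $(x,f)$. By Lemma~\ref{l.nozero}, the kernel of $T_z$ has real dimension at most $2$. By Lemma~\ref{l.fredholm}, it is therefore a complex line and $T_z$ is onto. Thus, locally in $z$, the kernel is spanned by a vector $(F_z,H_z)$ that depends holomorphically on $z$.

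Apply Lemma~\ref{l.nozero} to all complex multiples of this vector. It says that the real-linear map
\[
\lambda\mapsto\Re\bigl(\lambda F_z(x)\bigr)+i\Im\bigl(\lambda F_z(f)\bigr)
\]
is injective, so its determinant $\Re\bigl(F_z(x)\overline{F_z(f)}\bigr)$ is not $0$. The quotient $F_z(x)/F_z(f)$ does not depend on the choice of spanning vector. It is thus an entire function of $z$ whose real part never vanishes, and so it is constant. Its value is $1$, because $F_0$ is a constant function.

We have shown that $F_z(x)=F_z(f)$ at every corner. By connectedness, $F_z$ is a nonzero constant for each $z$. Taking $z=1$ gives $e^{-\psi}\in\overline\Hol$. This function is real and nonconstant, which contradicts $\Hol\cap\overline\Hol=\C$.
\end{proof}

\section{Stationarity and Singularity}\label{s.stationary}

We now consider random rooted plane networks, up to orientation-preserving isomorphism. Such a network $(G,o)$ is \defn{stationary} if $(G,X_1)$ has the same law as $(G,o)$. An object attached to $G$ is \defn{invariant} if it is chosen measurably, compatibly with isomorphisms, and without reference to the root. For measurability, we use the dipoles $q_e$ as coordinates on $\partial G$. Conditioning on an invariant event preserves stationarity.

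The following zero-one law is a form of the argument used in \cite{AHNR1} to exclude atoms.

\begin{Lemma}\label{l.zeroone}
Let $(G,o)$ be stationary, with an invariant countable family of disjoint shift-invariant events for the walk on $G$. Almost surely, either all these events are null or one of them has probability $1$.
\end{Lemma}

\begin{proof}
Let $s(x)$ be the largest of their $\P_x$-probabilities. This function is subharmonic, so $s(X_n)$ converges a.s. As this sequence is also stationary, $s$ is a.s.\ constant. If it is positive, then it equals $1$ by L\'evy's law.
\end{proof}

\begin{Proposition}\label{p.stationary}
A stationary hyperbolic plane network is a.s.\ admissible. Every invariant nonempty closed subset of $\partial G$ is a.s.\ a single point or the whole circle.
\end{Proposition}

\begin{proof}
Hyperbolicity makes the shift-invariant $\sigma$-field of the walk nontrivial. By Lemma~\ref{l.zeroone}, this $\sigma$-field has no atoms. Hence some bounded harmonic function has a limit along the walk with a continuous distribution. Two independent walks give it different limits, so they share only finitely many vertices. Now apply Proposition~\ref{p.drawing}.

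For a closed set other than the circle, apply Lemma~\ref{l.zeroone} to the events that $X_\infty$ lies in the various complementary arcs. Since $\nu$ has full support, one of these arcs has measure $1$, and its complement is a point.
\end{proof}

We can now answer Question~\ref{q.main}.

\begin{Theorem}\label{t.dichotomy}
Let $(G,o)$ be a stationary random plane network that is a.s.\ hyperbolic. Almost surely, one of the following holds.
\begin{enumerate}
\item The harmonic measures $\nu$ and $\nu\dg$ are mutually singular.
\item They are equivalent, and there is exactly one point of $\partial G$ from which they are proportional.
\end{enumerate}
In particular, they are a.s.\ singular unless an invariant boundary point exists with positive probability.
\end{Theorem}

\begin{proof}
Condition on the event that $\nu$ and $\nu\dg$ are not singular. Apply Lemma~\ref{l.zeroone} to the event that $X_\infty$ lies in the set on which $\nu$ is absolutely continuous with respect to $\nu\dg$. We get $\nu\ll\nu\dg$. In particular, $\nu\dg$ has full support. Let $S$ be the set of points from which the harmonic measures are proportional. It is invariant, and it is closed by Proposition~\ref{p.fromboundary}(a).

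\emph{The set $S$ is nonempty.} Fix a point $\xi$ and a side $\pm$. Given three other distinct points $\eta_1,\eta_2,\eta_3$, let $r_{ij}$ be the ratio of $m\dg_{\xi\pm}$ to $m_{\xi\pm}$ on the open arc between $\eta_i$ and $\eta_j$ that avoids $\xi$. With $\eta_j$ denoting the middle point in $\partial G\setminus\{\xi\}$, and $\eta_i,\eta_l$ the other two, put
\[
\Delta_x(\xi\pm):=\int\min\bigl\{1,|\log(r_{ij}/r_{jl})|\bigr\}\,d\nu_x^{\otimes3}.
\]
This does not depend on how $m_{\xi\pm}$ and $m\dg_{\xi\pm}$ are normalised. As $\nu_x$ has full support, it vanishes iff they are proportional.

Let $\eta_1:=X_\infty$, and let $\eta_2,\eta_3$ be the limits of two further independent walks from $X_n$. Since $\nu_{X_n}$ converges weakly to the point mass at $X_\infty$, both $\eta_2$ and $\eta_3$ tend to $X_\infty$ in probability. By Lebesgue's differentiation theorem, $r_{12}$ and $r_{13}$ tend in probability to the same limit, namely the density at $X_\infty$ of the absolutely continuous part of $m\dg_{\xi\pm}$ with respect to $m_{\xi\pm}$. This density is positive because $\nu\ll\nu\dg$. The three points are exchangeable, so $\Delta_{X_n}(\xi+)\to0$ in probability.

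The law of $\inf_\xi\Delta_{X_n}(\xi+)$ does not depend on $n$. Hence $\inf_\xi\Delta_o(\xi+)=0$ a.s. Take a minimising sequence that is constant or converges from one side to a point $\zeta$. Proposition~\ref{p.fromboundary}(a) and bounded convergence show that $\zeta\in S$.

\emph{The set $S$ is not the whole circle.} Suppose that it is. By Proposition~\ref{p.fromboundary}(b), for $\nu$-a.e.\ $\xi$, the measure $\Theta\dg(\xi,\cdot)\,\nu\dg$ is then a multiple of $\Theta(\xi,\cdot)\,\nu$. Therefore $\nu\dg$ is equivalent to $\nu$, and $dN\dg/dN$ depends only on its first argument. Being symmetric, it is constant. This contradicts Theorem~\ref{t.selfdual}.

By Proposition~\ref{p.stationary}, $S$ is a single point $\zeta$. By Proposition~\ref{p.fromboundary}, $\nu$ and $\nu\dg$ are equivalent away from $\zeta$. It remains to show that $\zeta$ is not an atom of $\nu\dg$. Let $I_n$ be the arc between the points $\eta_1$ and $\eta_2$ above that avoids $\zeta$. Then $N\dg(\{\zeta\}\times I_n)$ tends to $0$ in probability, while its law does not depend on $n$. So it is $0$ a.s., and therefore $\nu\dg(\{\zeta\})=0$.
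\end{proof}

The only consequence of unimodularity that we need is the following. If $\E[c(o)]<\infty$, then biasing by $c(o)$ gives a \defn{reversible} law, one under which $(G,o,X_1)$ and $(G,X_1,o)$ are equally distributed \cite[Section 4]{AL}. For simple random walk, $c(o)$ is the degree of the root.

\begin{Theorem}\label{t.unimodular}
Let $(G,o)$ be a unimodular random plane network with $\E[c(o)]<\infty$ that is a.s.\ hyperbolic. Then $\nu$ and $\nu\dg$ a.s.\ have full support and are mutually singular.
\end{Theorem}

\begin{proof}
Pass to the reversible law. Two independent walks from $o$ then form a stationary path $(X_n)_{n\in\Z}$. Suppose that an invariant boundary point $\zeta$ exists with positive probability, and condition on this. The event that $(X_{-\infty},\zeta,X_\infty)$ is in anticlockwise order is shift-invariant. By symmetry, it has probability $1/2$ given $(G,o)$.

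On the other hand, approximating by events that involve finitely many steps and then shifting shows that a shift-invariant event agrees a.s.\ both with an event of $G$ and the future and with an event of $G$ and the past. These are independent given $(G,o)$, so the conditional probability is $0$ or $1$. Thus there is no invariant boundary point. Theorem~\ref{t.dichotomy} gives singularity, and Proposition~\ref{p.stationary} shows that the support of $\nu\dg$ is $\partial G$.
\end{proof}

Finally, we return to Curien's question. A point $\xi\in\partial G$ can be recorded on $G$ by the marks $q_e(\xi)$, which do not affect the walk.

\begin{Corollary}\label{c.curien}
Let $(G,o)$ be a hyperbolic unimodular plane graph of finite expected degree, biased by the degree of $o$. Choose $\xi$ with law $\nu_o$ and, independently, a uniformly random face $f$ at $o$. Then the marked graph $(G,o,\xi)$ is stationary for simple random walk, but the law of $(G\dg,f,\xi)$ is singular to every stationary law.
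\end{Corollary}

\begin{proof}
By reversibility, $o$ is one random-walk step from $X_1$ when we condition on $(G,X_1)$. As $x\mapsto\nu_x$ is harmonic, the conditional law of $\xi$ is $\nu_{X_1}$. This proves stationarity.

We may count the faces at $o$ with multiplicity, since this does not change the measure class. The unmarked graph $(G\dg,f)$ is then reversible \cite[Example 9.6]{AL}. A step of the dual walk thus preserves the measure class of $(G\dg,f,\xi)$. Hence the part of a stationary law that is absolutely continuous with respect to this class is itself stationary. Suppose that this part is nonzero, and disintegrate it over the law of $(G\dg,f)$. We obtain finite measures $\kappa_f\ll\nu$ on $\partial G$, and reversibility shows that $f\mapsto\kappa_f$ is harmonic. The total mass of $\kappa_{Y_n}$ is a stationary integrable martingale, so it is constant. Condition on its being positive, and normalise it to be $1$.

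Because $\kappa_f$ has no atoms and $\nu\dg_f$ has full support,
\[
\sup\bigl\{\kappa_f(I): I\text{ an arc},\ \nu\dg_f(I)\le\epsilon\bigr\}\to0\qquad\text{as }\epsilon\to0 .
\]
The law of this supremum at $f=Y_n$ does not depend on $n$. For an arc $I$, we have $\nu\dg_{Y_n}(I)\to0$ on the event $Y_\infty\notin I$. Hence $\kappa_{Y_n}(I)\to0$ in probability on that event. Since $\kappa_{Y_n}(I)$ is a martingale with values in $[0,1]$, it follows that $\kappa_f(I)\le\nu\dg_f(I)$. Applying this to a countable dense family of arcs and their complements gives $\nu\dg_f=\kappa_f\ll\nu$. This contradicts Theorem~\ref{t.unimodular}.
\end{proof}

\section{Optimality of the Dichotomy}\label{s.optimal}

We show that the second case of Theorem~\ref{t.dichotomy} occurs, so that stationarity cannot replace unimodularity in Theorem~\ref{t.unimodular}.

A dyadic lattice graph is given by cosets $\Lambda_n$ of $2^{-n}\Z$ in $\R$, for $n\in\Z$, with $\Lambda_n\subset\Lambda_{n+1}$. Its level $n$ is a copy of $\Lambda_n$ at height $2^{-n}$ in the upper half-plane. Consecutive vertices of a level are adjacent, and each vertex is joined to the one directly below it. Call a vertex \defn{even} if it has an upper neighbour and \defn{odd} otherwise. With unit conductances, the primal and dual harmonic measures are singular \cite{LW}.

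\begin{Proposition}\label{p.example}
Give conductance $2$ to the edge below each odd vertex of a dyadic lattice graph, and conductance $1$ to all other edges. The resulting networks are hyperbolic and carry a stationary law. For each of them, both $\nu$ and $\nu\dg$ are equivalent to Lebesgue measure on $\R$.
\end{Proposition}

\begin{proof}
The rooted networks form a compact space on which the walk is a Feller chain, so a stationary law exists. Fix one of the networks, with $\Lambda_0=\Z$. On level $n$, put $y:=2^{-n}$ at even vertices and $y:=\frac34\,2^{-n}$ at odd ones. Put $y\dg:=2^{-n}$ on the faces between levels $n$ and $n+1$. One checks directly that both functions are harmonic. Positive martingales converge, so the levels of both walks tend to $+\infty$.

Now keep only the levels $n\ge1$ and reduce modulo $1$. This gives a plane network with one new face at the top, where we set $y\dg:=1$. On it, $y$ tends to $0$ at infinity and is harmonic except at the even vertex $o$ of level $1$. Thus $y$ is a multiple of $g(\cdot,o)$. The current $c\,dy$ has the same value on all $2^n$ edges from level $n$ to level $n+1$. A smooth function $\varphi$ of the horizontal position has finite energy. Summing \eqref{e.current} level by level therefore gives $\E_o[\varphi_\infty]=\int_0^1\varphi$, so the horizontal position has a uniformly distributed limit. The same argument with $y\dg$ applies to the dual walk from the top face.

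In both the original and the reduced network, the walks eventually stay below level $2$. There the original network is invariant under integer translations and covers the reduced one. Hence both limits in the original network have laws equivalent to Lebesgue measure. In particular, the half-plane picture is an admissible drawing once it is mapped conformally to the disc. Finally, a smooth compactly supported function on the closed half-plane has finite energy and can have a nonconstant limit along the walk, so the network is hyperbolic.
\end{proof}

Replacing each edge of conductance $2$ by two parallel edges gives the same example for simple random walk.

\end{document}
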